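# Solving SDD Linear Systems in Linear Work and Polylogarithmic Depth

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized algorithm that solves an $n\times n$ symmetric diagonally dominant (SDD) system with $m$ nonzeros to accuracy $\varepsilon$ in $O(m\log(1/\varepsilon))$ expected work and $O(\log^{2+\theta}n\,\log(1/\varepsilon))$ expected depth, for any fixed $\theta>0$. For constant $\varepsilon$ the work is optimal. It improves on the best previous parallel and sequential work bounds.

## 1. Introduction

Spielman and Teng [ST] showed that SDD systems can be solved in nearly linear time. Blelloch, Gupta, Koutis, Miller, Peng and Tangwongsan [BGK] obtained nearly linear work with depth $m^{1/3+\theta}$. The table lists the main bounds since then, for constant accuracy.

| Source | Work | Depth |
|---|---|---|
| Blelloch et al. [BGK] | $m\log^{O(1)}n$ | $m^{1/3+\theta}$ |
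| Peng–Spielman [PS], condition number $\kappa$ | $m\log^{O(1)}(n\kappa)$ | $\log^{O(1)}(n\kappa)$ |
| Sparsified Cholesky [LPS, KLPSS] | $m\log^{O(1)}n$ | $\log^{O(1)}n$ |
| Sachdeva–Zhao [SZ] | $m\log^3 n\log\log n$, or $(m+n\log^5n)\log n\log\log n$ | $\log^2n\log\log n$ |
| Cohen et al. [CKM] | $m\sqrt{\log n}\,(\log\log n)^{O(1)}$ | sequential |
| Jambulapati–Sidford [JS] | $m(\log\log n)^{6+2\sqrt{10}+\theta}$ | sequential |
| **This paper** | $m$ | $\log^{2+\theta}n$ |

Linear time was previously known when $m\ge n\log^{C}n$ for a suitable constant $C$ [KLP], or after superlinear preprocessing [LPS].

**Theorem 1.** Fix $\theta>0$. There is a randomized algorithm that, given an $n\times n$ SDD matrix $A$ with $m\ge n$ nonzeros, a vector $b$, and $\varepsilon\in(0,1/2]$, returns $\tilde x$ with
$$\mathbb E\,\|\tilde x-A^+b\|_A^2\le\varepsilon^2\|A^+b\|_A^2 .$$
Its expected work is $O(m\log(1/\varepsilon))$ and its expected depth is $O(\log^{2+\theta}n\,\log(1/\varepsilon))$.

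This is the form of error guarantee used in [JS]. Running with accuracy $\varepsilon\sqrt\delta$ gives relative error at most $\varepsilon$ with probability $1-\delta$.

**Model.** We use a randomized CRCW PRAM with $\Theta(\log n)$-bit words and the usual word operations, including multiplication. Random words and biased coins cost one step. As usual for these solvers, real arithmetic is exact and has unit cost. We may read the binary exponent of an edge weight.

We assume that the exponents of the nonzero entries, and of the nonzero excesses $A_{ii}-\sum_{j\ne i}|A_{ij}|$, fit in a word. This allows magnitudes $2^{\pm n^{O(1)}}$. The bounds do not depend on the condition number.

The constants are large, and we do not analyze rounding errors. Our depth is slightly larger than that of [SZ].

**Method and credit.** We alternate two reductions.

*Vertex reduction* (Section 6) divides the number of vertices by a large constant and multiplies the number of edges by a constant. It adapts [PS, LPS, KLPSS].

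*Edge reduction* (Sections 3–5) is the new part. It builds on preconditioning in expectation [CKM] and removes two sources of superconstant overhead.

1. One must certify in linear time that most edges have small effective resistance in a sparse subgraph. We use random-shift clustering [LS, BGK, MPX] and averaging over edge-disjoint subgraphs [KP, Kou, JS]. Recursion shrinks the graph exponentially in a parameter while losing only a polynomial factor, which averaging recovers. The certificate has $O(\log n)$ bits per endpoint, so an edge is tested in constant time. Separation frequencies in random clusterings also certify resistances in [BZ], with polylogarithmic overhead.

2. A constant-rate sample need not be a spectral sparsifier. The error of an inexact recursive solve can therefore be large in the original norm, and solving to accuracy $1/\mathrm{polylog}\,n$ would cost a factor $\log\log n$. We keep only the fine-scale part of each recursive answer and recompute the rest on a smaller graph. This uses a hierarchical basis in the spirit of [Yse].

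## 2. Preliminaries

Graphs may have parallel edges. For a positively weighted graph or edge set $G$ with Laplacian $L_G$, write
$$\|x\|_G^2=x^\top L_Gx=\sum_{e=uv\in G}w_e(x_u-x_v)^2 .$$
Logarithms are binary. Fix a rational $\theta\in(0,1/2]$, on which constants may depend. We prove the depth bound with exponent $2+16\theta$, which suffices.

**Reduction to a connected Laplacian** [Gre]. Create vertices $i^+,i^-$ for every index $i$, and add the following edges.

- A negative off-diagonal entry gives edges $i^+j^+$ and $i^-j^-$ of weight $|A_{ij}|$.
- A positive off-diagonal entry gives edges $i^+j^-$ and $i^-j^+$ of weight $A_{ij}$.
- A positive excess $s_i$ gives an edge $i^+i^-$ of weight $s_i/2$.

The Laplacian maps $(x,-x)$ to $(Ax,-Ax)$. Project $(b,-b)$ onto its range by subtracting the mean on each component. Then join the components by unit bridges, which carry no current. An approximate solution $(y,y')$ yields $(y-y')/2$ with no larger relative error.

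Let $M=O(m)$ bound the numbers of vertices and edges of this graph, and put $\Lambda=(\log M)^\theta$. We assume that $M$ exceeds a sufficiently large constant. The value $M$ stays fixed, while $n,m$ now describe subproblems. The algorithm has only polylogarithmically many subproblems per refinement step, so we omit additive $\mathrm{polylog}\,M$ terms from their work.

We use the following known results.

- **(T1)** On inputs of size at most $M^{O(1)}$, the following take linear expected work and $O(\log M)$ expected depth: prefix sums and Euler-tour computations on forests [Ja], grouping by key [GSSB], building a dictionary with constant-time lookup [GMV], and finding a maximum spanning forest [CKT].
- **(T2)** A set of $O(\log M)$ word-sized integers supports insertion, predecessor and rank queries in constant time each [PT].
- **(T3)** A graph on $s$ vertices has a reweighted subgraph with $O(s/\eta^2)$ edges whose Laplacian is within factors $e^{\pm\eta}$ of the original. It can be found deterministically in polynomial time [BSS].
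- **(T4)** If independent $s\times s$ matrices satisfy $0\preceq Y_i\preceq\alpha I$ and $\mathbb E\sum Y_i=I$, then $\Pr[\lambda_{\min}(\sum Y_i)\le1/2]\le se^{-1/(8\alpha)}$ [Tro].
- **(T5)** A Laplacian system can be solved to constant relative error, with high probability, in $O(m\log^3n\log\log n)$ work and $O(\log^2n\log\log n)$ depth [SZ, Theorem 1.1].

A *$p$-sample* contains each item independently with probability $p$. It can be drawn from an array of length $m$ in expected work $O((1+pm)\log(2/p))$. To do so, cut the array into pieces of power-of-two length near $1/p$, decide which pieces contain a sampled item, and bisect those using the conditional probabilities.

An *$(n,m)$-instance*, for real numbers $n\le m$, is a connected graph $G$ with at most $n$ vertices and $m$ edges, together with $b\perp\mathbf 1$. A *trial* is a run of a procedure that, for every such $b$, returns with probability at least $1/2$ a vector $x$ satisfying
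$$\|x-L_G^+b\|_G\le\tfrac12\|L_G^+b\|_G .$$

**Lemma 2.** Using $O(\log(2/\eta))$ trials on $G$, with $O(m)$ extra work and $O(\log M)$ extra depth per trial, one obtains $x$ with $\mathbb E\|x-L_G^+b\|_G^2\le\eta^2\|L_G^+b\|_G^2$.

*Proof.* Start at $x=0$. Run a trial on the residual $r=b-L_Gx$, obtaining $z$. Add $(z^\top r/\|z\|_G^2)z$ to $x$, or do nothing if $\|z\|_G=0$. This step minimizes the error along $z$. The squared error never increases, and it falls by a factor of at least four with probability at least $1/2$. Each repetition therefore multiplies its expectation by at most $5/8$. ∎

## 3. Random partitions that certify low resistance

Graphs in this section are unweighted. The *size* of a graph is its number of vertices plus its number of edges.

A *separator* is a distribution over partitions of a vertex set. Write $\delta(u,v)$ for the probability that $u$ and $v$ lie in different parts. If we draw a partition and give each part an independent fair bit, the bits of $u$ and $v$ differ with probability $\delta(u,v)/2$.

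A *sketch* consists of $\ell=\lceil100\log M\rceil$ independent labelings of this kind. It occupies $O(1)$ words per vertex. Given sketches of $t$ separators, we can sketch their uniform mixture in $O(t)$ work per vertex: choose a separator independently for each bit position, and combine the sketches with bit masks.

**Lemma 3.** Let $Q$ be a multiset of pairs from an $N$-element set, and let $S$ be a $p$-sample of $Q$. For any separator, even one depending on $S$,
$$\mathbb E\sum_{e\in Q}\delta(e)\le\frac2p\Big(\mathbb E\sum_{e\in S}\delta(e)+2N\Big).$$

*Proof.* Let $Q(U)$ and $S(U)$ count the pairs crossing a cut $U$. Then
$$\mathbb E e^{-S(U)}=(1-p(1-1/e))^{Q(U)}\le e^{-pQ(U)/2}.$$
Thus $Y=\max_U\big(pQ(U)/2-S(U)\big)$ satisfies $\mathbb Ee^Y\le2^N$, and so $\mathbb EY\le N$. Averaging over the cut given by a random labeling yields
$$\frac p4\sum_{e\in Q}\delta(e)-\frac12\sum_{e\in S}\delta(e)\le Y .$$
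Take expectations. ∎

**Clustering.** Given integers $q,D$, draw independent shifts $r_z\in\{0,\dots,D\}$ with $\Pr[r_z\ge k]=(1-1/q)^k$ for $0\le k\le D$. Each vertex $u$ joins the center $z$ maximizing $r_z-\mathrm{dist}(z,u)$, with ties broken by a fixed order on centers.

If $u$ joins $z$, so does every vertex on a shortest path from $u$ to $z$. Hence each cluster has a spanning tree of depth at most $D$. The clusters and trees are found in $D$ rounds of edge relaxations. Call a cluster *saturated* if its center has shift $D$. For every edge $uv$,
$$\Pr[u\text{ lies in an unsaturated cluster not containing }v]\le2/q.\tag{1}$$

To see this, fix $z$ and all other shifts. Let $k\ge0$ be the least shift for which $u$ would join $z$. If $r_z\ge k+2$, then $v$ joins $z$ too. So the event in (1), with center $z$, requires $r_z\in\{k,k+1\}$ and $r_z<D$. This has probability at most $(2/q)\Pr[r_z\ge k]$, which is $2/q$ times the probability that $u$ joins $z$. Remove the conditioning and sum over $z$.

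**Lemma 4.** There is a constant $q_*$ with the following property. Let $G$ have size $s\le M^{3/2}$, and let $q\in[q_*,\Lambda]$ be an integer. In expected work $O(q^6s)$ and expected depth $O(\Lambda^5\log^2M)$ one can construct a separator and draw a sketch of it, such that:

**(a)** always, $(1-\delta(u,v))\,|x_u-x_v|\le4q\|x\|_G$ for all $u,v,x$;

**(b)** $\mathbb E\sum_{e\in G}\delta(e)\le50s/q$.

*Proof.* The construction is recursive. Put $q_i=8^iq$, and let $I$ be the first index with $q_I>8\Lambda$. Then $I\ge2$ and $q_{I-1}>\Lambda$. Set
$$D_i=q_i^2\ \ (i<I),\qquad D_I=q_I\lceil3\log M\rceil,\qquad t_i=400q_i^2D_{i+1}\ \ (i<I).$$
Since $\log M\le q_{I-1}^{1/\theta}$, we have $t_i\le q_i^{O(1)}$ for all $i<I$.

By downward induction on $i$, we prove (a) with constant $4\sqrt{D_i}$ and (b) with parameter $q_i$. Level $i$ will multiply the size by at most $t_i$ in the worst case. All sizes are therefore at most $M^{3/2}2^{O((\log\log M)^2)}\le M^2$.

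*Last level.* Cluster once with parameters $q_I,D_I$, and use this single partition as the separator. Property (a) follows from Cauchy–Schwarz along a tree path. A saturated cluster exists with probability at most $M^2e^{-3\log M}\le1/q_I$. Together with (1), this gives (b).

*Other levels.* Drop the index $i$, and put $D'=D_{i+1}$, $\Delta=2^q$ and $p=q/\Delta$. We perform $t$ rounds. Round $c$ works in $G$ with the edge sets $F_1,\dots,F_{c-1}$ removed.

1. Cluster with parameters $q,D$. Each vertex has shift $D$ with probability at most $1/\Delta$.

2. List each saturated cluster in preorder of its tree. Group its vertices by $\lfloor\sigma/\Delta\rfloor$, where $\sigma$ is the total degree of the preceding vertices. Make the last vertex of each group a singleton *block*, and the rest of the group, if nonempty, another block. Choose a representative in each block.

   Every nonsingleton block has total degree below $\Delta$. The expected number of blocks is at most $4s/\Delta$.

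3. Let $Q_c$ be the current edges with both ends in saturated clusters, viewed as pairs of blocks. Take a $p$-sample of $Q_c$. Discard all sampled edges at any nonsingleton block touched by more than $q^2$ sampled edges. The remaining edges form a graph $G'_c$ on the blocks.

   By Markov's inequality, a sampled edge is discarded with conditional probability at most $2p\Delta/q^2=2/q$.

4. Extend each edge of $G'_c$ along the cluster trees to the representatives of its two blocks. This gives a walk of length at most $5D$. Let $F_c$ be the union of these walks.

Recurse once, on the disjoint union of $G'_1,\dots,G'_t$, obtaining a separator $\delta'$. This union has expected size at most $2tps$.

For each $c$, define a separator $\delta_c$ on $G$. Its parts are the unsaturated clusters of round $c$, together with the unions of round-$c$ blocks given by the recursive partition. Output the uniform mixture $\delta=\frac1t\sum_c\delta_c$. Its sketch is assembled from the recursive sketch and fresh random strings for the unsaturated clusters.

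*Proof of (a).* A subtree is an interval in preorder, so at most two blocks have vertices both inside and outside it. These blocks are not singletons. Consequently the walks of step 4 use each edge at most $4q^2+1\le5q^2$ times.

Let $x^{c}$ give each round-$c$ block the value of $x$ at its representative, and give all other blocks zero. Cauchy–Schwarz along the walks shows that
$$\|x^c\|_{G'_c}\le5q\sqrt D\,\|x\|_{F_c}.$$
If $u,v$ both lie in saturated clusters, move them to their representatives and apply the induction hypothesis to $x^c$. This gives
$$(1-\delta_c(u,v))|x_u-x_v|\le2\sqrt{2D}\,\|x\|_G+20q\sqrt{DD'}\,\|x\|_{F_c}.$$
The same inequality holds if $u,v$ share an unsaturated cluster. In all remaining cases its left side is zero.

The sets $F_c$ are disjoint, so $\frac1t\sum_c\|x\|_{F_c}\le\|x\|_G/\sqrt t$. Averaging over $c$ gives the constant $(2\sqrt2+1)\sqrt D\le4\sqrt D$.

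*Proof of (b).* Fix $c$. The expected number of previously removed edges is at most $5Dtps$. This is at most $s/q$ when $q_*$ is large, because $p=q2^{-q}$ and $Dt\le q^{O(1)}$.

By (1), current edges outside $Q_c$ contribute at most $4s/q$ to $\mathbb E\sum_e\delta_c(e)$. For $Q_c$, apply Lemma 3 conditionally on everything before the sampling in step 3. Its expected contribution is at most
$$\frac2p\Big(\mathbb E\sum_{e\in G'_c}\delta'(e)+\frac{2ps}q+\frac{8s}\Delta\Big)
=\frac2p\,\mathbb E\sum_{e\in G'_c}\delta'(e)+\frac{20s}q .$$
Averaging over $c$ and using the induction hypothesis,
$$\mathbb E\sum_{e\in G}\delta(e)\le\frac{25s}q+\frac2{pt}\cdot\frac{50\cdot2tps}{8q}=\frac{50s}q .$$

*Cost.* Level $i<I$ costs $O(t_iD_i)$ work per unit of size, and level $I$ costs $O(D_I)$. At level zero the total is $O(q^6s)$. Level $i\ge1$ has expected size at most $s\,q_{i-1}^{O(1)}2^{-q_{i-1}}$ and costs $q_{i-1}^{O(1)}$ per unit. These levels cost $O(s)$ in total.

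The depth is $O\big((D_I+\sum_{i<I}t_iD_i)\log M\big)=O(\Lambda^5\log^2M)$. ∎

## 4. Certificates for weighted graphs

In this section and the next, $G=(V,E,w)$ is the graph of an $(n,m)$-instance with
$$\sqrt M\le m\le M^{5/4},\qquad d_*\le d:=m/n\le2\log^{16}M,\tag{2}$$
where $d_*$ is a sufficiently large constant. Put
$$\gamma=15/16,\qquad d_j=d\gamma^{-j},\qquad q_j=\lfloor d_j^{\theta/40}\rfloor,\qquad\alpha_j=d_j^{-1/8}.$$
Let $J\ge0$ be the first index with $d_J\ge\log^{16}M$. Then $J=O(\log\log M)$ and $d_J\le2\log^{16}M$. Also $q_*\le q_j\le\Lambda$ for $j\le J$.

### 4.1 A contraction hierarchy

Compute a maximum-weight spanning tree $T$. We contract it in Borůvka rounds with random mating. Before round $i\ge0$, the vertices are partitioned into subtrees of $T$, called *level-$i$ clusters*. Their representatives form a set $R_i$ with $|R_i|\le\max(1,n\gamma^i)$. Initially $R_0=V$. The *volume* of a cluster is the sum of the unweighted $G$-degrees of its vertices.

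If $|R_i|\le\max(1,n\gamma^{i+1})$, round $i$ does nothing. Otherwise at least half of the clusters have volume at most $5d_i$. Each of these selects its heaviest outgoing tree edge. All clusters flip coins. A selecting cluster with tails merges into its selected neighbor if that neighbor has heads, and the neighbor keeps its representative.

In expectation at least $|R_i|/8$ clusters merge. We redraw the coins until at least $|R_i|/16$ do, which takes $O(1)$ expected attempts. Working on the contracted tree, all rounds take $O(n)$ expected work and $O(\log^2M)$ expected depth.

When the cluster of representative $z$ merges in round $i$, say that $z$ has *level* $i$. Let its parent $\pi(z)$ be the new representative, and let $w_z$ be the weight of the selected edge. We call $(z,\pi(z))$ the *link of $z$*. The links form a rooted tree on $V$ in which levels increase toward the root, whose level is $\infty$. A vertex counts as its own ancestor.

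The descendants of a nonroot vertex $z$ are exactly its cluster at the time it merges. By the cut property of $T$,
$$\text{every edge of $G$ leaving the descendants of $z$ has weight at most }w_z.\tag{3}$$

Let $\rho_i(u)$ be the first ancestor of $u$ in $R_i$. It can be found in $O(i+1)$ steps. Define $(P_ix)_u=x_{\rho_i(u)}$, and let $V_i$ be the range of $P_i$. Thus $V_i$ consists of the vectors constant on level-$i$ clusters, and $V_{i+1}\subseteq V_i$.

**Lemma 5.** For $x\in V_i$,
$$\|x-P_{i+1}x\|_G\le\sqrt{10d_i}\,\|x\|_T.\tag{4}$$
For every $x\in\mathbb R^V$,
$$\sum_{z\text{ of level }i}w_z(x_z-x_{\pi(z)})^2\le d_i^{2i}\|x\|_T^2.\tag{5}$$

*Proof.* The merges of round $i$ use distinct tree edges. Hence the left side of (5) is at most $\|P_ix\|_T^2$.

For $x\in V_i$, the vector $x-P_{i+1}x$ equals $x_z-x_{\pi(z)}$ on each merging cluster and is zero elsewhere. By (3), the total weight leaving such a cluster is at most $5d_iw_z$. The inequality $(a-b)^2\le2a^2+2b^2$ now gives (4).

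For arbitrary $x$, (4) implies $\|P_{i+1}x\|_T\le(1+\sqrt{10d_i})\|P_ix\|_T\le d_i\|P_ix\|_T$. Thus $\|P_ix\|_T\le d_i^{\,i}\|x\|_T$, which proves (5). ∎

### 4.2 Removing the weights

The *class* of an edge $e$ is $\lfloor\log w_e\rfloor$. Put
$$h_i=\lceil\log(10d_i^{2i+3})\rceil=O(\log^2d_i).$$
For $z$ of level $i$, define the threshold $\tau_z=\lfloor\log w_z\rfloor-h_i$. The root has threshold $-\infty$. The link of $z$ is *$c$-heavy* if $c\le\tau_z$, and *$c$-active* if $\tau_z<c\le\tau_z+h_i$.

Let $\mathrm{stop}_j(u,c)$ be the first ancestor of $\rho_j(u)$ with threshold below $c$. It is the top of the component of $\rho_j(u)$ in the forest of $c$-heavy links on $R_j$. We have
$$\mathrm{stop}_{j+1}(u,c)=\mathrm{stop}_{j+1}(\mathrm{stop}_j(u,c),c).\tag{6}$$

**Lemma 6.** After $O(m)$ expected work and $O(\log M)$ expected depth, $\mathrm{stop}_j(u,c)$ can be found from $\rho_j(u)$ and $c$ in constant time.

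*Proof.* We must find the first ancestor of a given vertex with threshold below $c$. Let $i^*=O(\log\log M)$ be the first index with $d_{i^*}\ge\log M$.

There are at most $m/\log M$ vertices in $R_{i^*}$, each with $O(\log M)$ ancestors. For each of them, store the successive record minima of the ancestors' thresholds using (T2), with the corresponding ancestors indexed by rank. One predecessor query then gives the answer.

Deleting $R_{i^*}$ leaves trees with at most $5\log M$ vertices each, by the volume bound. Store the thresholds of each such tree using (T2). For each of its vertices, store the threshold ranks and local names along the path to the top of that tree. This list has $O((\log\log M)^2)$ bits and is obtained from the parent's list in constant time.

Given the list and the rank of $c$, a universal table of size $2^{O((\log\log M)^2)}$ returns the answer or reports that it lies above this tree. In the second case, continue from the parent of the tree's top vertex, which lies in $R_{i^*}$. ∎

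An edge $e=uv$ of class $c$ has two *level-$j$ nodes*,
$$a_j(e)=(\mathrm{stop}_j(u,c),c),\qquad b_j(e)=(\mathrm{stop}_j(v,c),c).$$
Call $e$ *live at level $j$* if they differ. By (6), an edge that is not live stays so at all later levels.

Let $A_j$ consist of the nodes $(\mathrm{stop}_j(z,c),c)$ for which $z$ is an endpoint of a $c$-active link of level at least $j$. A level-$i$ link is active for $h_i$ classes, so
$$|A_j|\le2\sum_{i\ge j}\frac{m}{d_i}h_i\le\frac m{\sqrt{d_j}}.$$
We can list $A_j$ and build a dictionary for it in $O(m/\sqrt{d_j})$ expected work.

**Lemma 7.** Both level-$j$ nodes of a live edge belong to $A_j$. Moreover, let $x\in V_j$ and put $\hat x_{(z,c)}=2^{c/2}x_z$. For $e=uv$ of class $c$, put
$$\epsilon_e=\Big|\,2^{c/2}|x_u-x_v|-|\hat x_{a_j(e)}-\hat x_{b_j(e)}|\,\Big|.$$
Then $\big(\sum_{e\in E}\epsilon_e^2\big)^{1/2}\le16\|x\|_T/d_j$.

*Proof.* By (3), every link on the path from $\rho_j(u)$ to $\rho_j(v)$ is $c$-heavy or $c$-active. The edge is live exactly when the path contains an active link. In that case, the first and last active links touch the heavy components of $\rho_j(u)$ and $\rho_j(v)$. This proves the first claim.

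We have $\epsilon_e\le2^{c/2}\sum_z|x_z-x_{\pi(z)}|$, where $z$ ranges over certain $c$-heavy links. For a live edge these are the links on the two climbs to the stops. Otherwise they are the links on the path from $\rho_j(u)$ to $\rho_j(v)$. Each such $z$ has some level $i\ge j$, is an ancestor of $u$ or $v$, and satisfies $2^c\le2^{-h_i}w_z$.

An edge uses at most two links of level $i$, and each such link is used by at most $5d_i$ edges. By (5), the level-$i$ terms form a vector indexed by $E$ of norm at most
$$\big(10d_i\,2^{-h_i}d_i^{2i}\big)^{1/2}\|x\|_T\le\|x\|_T/d_i .$$
Sum over $i\ge j$, using $\sum_{i\ge j}1/d_i=16/d_j$. ∎

### 4.3 Certifying all levels at once

**Proposition 8.** In $O(m)$ expected work and $O(\Lambda^6\log^2M)$ expected depth, one can list sets $X_j\setminus T$, where $T\subseteq X_j\subseteq E$ for $0\le j\le J$, such that $\mathbb E|X_j\setminus T|=O(m/q_j)$. With probability at least $1-1/M$, for all $j\le J$, all $e=uv\notin X_j$ and all $x\in V_j$,
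$$w_e(x_u-x_v)^2\le\frac{\alpha_j}{q_j}\|x\|_{X_j}^2.\tag{7}$$

*Proof.* **A separator for each level.** Fix $j$, and put $q=q_j$, $r=\lfloor d_j^{1/4}\rfloor$ and $p=q/\sqrt{d_j}$. View the live edges as an unweighted graph on $A_j$.

Draw an $rp$-sample $S_j$ of the live edges, by sampling from $E$ and discarding those that are not live. Split it uniformly at random into $r$ parts. Each part is a $p$-sample, and forms a graph on its own copy of $A_j$ with expected size at most $2pm$.

Apply Lemma 4 to the disjoint union of these $r$ graphs. Let $\delta_j$ be the uniform mixture of the resulting $r$ separators on $A_j$, and let $\sigma_j$ be a sketch of it. The expected work is
$$O\big((q^6+\log d_j)\,rpm\big)=O(m/q).$$
Put $\delta_j(e)=0$ for edges that are not live. Lemmas 3 and 4(b) give
$$\mathbb E\sum_{e\in E}\delta_j(e)\le\frac2p\Big(\frac{100pm}q+2|A_j|\Big)=O(m/q_j).\tag{8}$$

Apply Lemma 4(a) to each copy and average. Since the parts are disjoint, every vector $y$ on $A_j$ satisfies
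$$(1-\delta_j(a,b))|y_a-y_b|\le\frac{4q}{\sqrt r}\Big(\sum_{f\in S_j}(y_{a_j(f)}-y_{b_j(f)})^2\Big)^{1/2}.$$
Take $y=\hat x$ for $x\in V_j$. If $\delta_j(e)\le1/2$, two uses of Lemma 7 give
$$\sqrt{w_e/2}\;|x_u-x_v|\le\frac{16}{d_j}\|x\|_T+\frac{8q}{\sqrt r}\Big(\|x\|_{S_j}+\frac{16}{d_j}\|x\|_T\Big).$$
Thus $w_e(x_u-x_v)^2=O(q^2/r)\,\|x\|_{T\cup S_j}^2$. We have $q^3/r=O(d_j^{-17/80})$ and $\alpha_j=d_j^{-10/80}$. For large $d_*$, therefore, (7) holds whenever $\delta_j(e)\le1/2$ and $X_j\supseteq T\cup S_j$.

**Combining the sketches.** We cannot afford to test every edge at every level. Instead define, for $j=J,J-1,\dots,0$ and $(z,c)\in A_j$,
$$\Sigma_j(z,c)=\sigma_j(z,c)\oplus\Sigma_{j+1}(\mathrm{stop}_{j+1}(z,c),c).$$
Here $\oplus$ is bitwise exclusive or, $\Sigma_{J+1}=0$, and $\Sigma_j=0$ outside $A_j$. Each entry takes constant work.

By (6) and Lemma 7, the string $\Sigma_j(a_j(e))\oplus\Sigma_j(b_j(e))$ is the exclusive or of $\sigma_i(a_i(e))\oplus\sigma_i(b_i(e))$ over the levels $i\in[j,J]$ at which $e$ is live. Conditional on the separators, the sketches are independent. The bits of this string are therefore independent, with mean
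$$\mu=\tfrac12\Big(1-\prod_{i=j}^J(1-\delta_i(e))\Big),\qquad\text{so}\qquad
\tfrac12\max_{j\le i\le J}\delta_i(e)\le\mu\le\tfrac12\sum_{i=j}^J\delta_i(e).$$

Say that $e$ *passes test $j$* if the string has fewer than $\ell/8$ ones. Ones are counted by table lookup. By Markov's inequality, $e$ fails with probability at most $4\sum_{i\ge j}\delta_i(e)$. If $\delta_i(e)>1/2$ for some $i\ge j$, then by Hoeffding's inequality $e$ passes with probability at most $e^{-\ell/32}\le M^{-3}$.

Apply test $0$ to every edge. Apply test $j$ only to edges that failed all earlier tests. Let $B_j$ be the edges that fail tests $0,\dots,j$, and set
$$X_j=T\cup S_j\cup B_j .$$
By (8), $\mathbb E|B_j|=O(\sum_{i\ge j}m/q_i)=O(m/q_j)$. Test $j$ takes $O(j+1)$ time per edge, so the total expected work is $O(m)$.

An edge outside $B_j$ passed some test $j'\le j$. By a union bound, with probability at least $1-m(J+1)M^{-3}\ge1-1/M$, every such edge has $\delta_j(e)\le1/2$, for every $j$. This proves (7). The depth is dominated by the $J+1$ uses of Lemma 4. ∎

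## 5. Edge reduction

The next lemma is a version of preconditioning in expectation [CKM] for affine subspaces. Its proof is a leave-one-out stability argument of the kind used in learning theory [BE]. Vectors in this section are taken modulo constants.

**Lemma 9.** Let $X$ be a connected spanning subgraph of $G$, let $W$ be a subspace, and let $\alpha\le1/10$. Suppose that $w_e(v_s-v_t)^2\le\alpha p\|v\|_X^2$ for all $e=st\notin X$ and all $v\in W$.

Let $Z$ consist of $X$ and a $p$-sample of the other edges, with the sampled weights divided by $p$. Fix $u$ and $b\perp\mathbf 1$. Let $x$ minimize $\frac12\|v\|_G^2-b^\top v$ over $u+W$, and let $y$ minimize $\frac12\|v\|_Z^2-b^\top v$ over $u+W$. Then
$$\mathbb E\|y-x\|_G^2\le3\alpha\|x\|_G^2 .$$

*Proof.* Write $a_e(v)=\sqrt{w_e}(v_s-v_t)$, let $\xi_e$ indicate that $e$ is sampled, and put $h=y-x\in W$. Let $\|\cdot\|_*$ be the Euclidean norm dual to $\|\cdot\|_X$ on $W$. The hypothesis says that $\|a_e\|_*^2\le\alpha p$.

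The two optimality conditions give, for all $v\in W$,
$$v^\top L_Zh=v^\top(L_G-L_Z)x=\phi(v),\qquad\text{where }\phi=\sum_{e\notin X}(1-\xi_e/p)\,a_e(x)\,a_e .$$
Taking $v=h$ and using $\|h\|_X\le\|h\|_Z$ gives $\|h\|_Z\le\|\phi\|_*$. The terms of $\phi$ are independent and have mean zero, so
$$\mathbb E\|h\|_Z^2\le\sum_{e\notin X}\frac{a_e(x)^2\|a_e\|_*^2}p\le\alpha\|x\|_G^2.\tag{9}$$

Now fix $e\notin X$ and all other sampling decisions. Use superscripts $0,1$ for the two values of $\xi_e$. Optimality gives
$$v^\top L_{Z^0}(y^0-y^1)=a_e(v)\,a_e(y^1)/p\qquad(v\in W).$$
Hence $a_e(y^0-y^1)=\lambda\,a_e(y^1)$, where $p\lambda$ is the squared dual norm of $a_e$ with respect to $\|\cdot\|_{Z^0}$ on $W$. As $Z^0\supseteq X$, we have $0\le\lambda\le\alpha$.

It follows that $a_e(h^0)=(1+\lambda)a_e(h^1)+\lambda a_e(x)$. For either value of $\xi_e$, therefore,
$$a_e(h)^2\le2(1+\alpha)^2a_e(h^1)^2+2\alpha^2a_e(x)^2 .$$
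Also $\mathbb E\,a_e(h^1)^2=\mathbb E[(\xi_e/p)\,a_e(h)^2]$. Summing over $e\notin X$ and adding the edges of $X$ gives
$$\mathbb E\|h\|_G^2\le2(1+\alpha)^2\,\mathbb E\|h\|_Z^2+2\alpha^2\|x\|_G^2 .$$
By (9), this is at most $3\alpha\|x\|_G^2$. ∎

**Proposition 10.** Put $a=\theta/80$. Under (2), a trial on an $(n,m)$-instance can be performed using, for each $j=0,\dots,J$, at most $O(\log^2d_j)$ trials on $(n\gamma^j,\,md_j^{-a})$-instances. The additional expected work is $O(m)$ and the additional expected depth is $O(\Lambda^6\log^2M)$.

*Proof.* **Algorithm.** Build the hierarchy and the sets $X_j$. Set $u_0=0$. For $j=0,\dots,J$, do the following.

1. Form $Z_j$ from $X_j$ and a fresh $(1/q_j)$-sample of the other edges, multiplying the sampled weights by $q_j$.

2. Let $g_j^*$ minimize $\frac12\|u_j+g\|_{Z_j}^2-b^\top g$ over $g\in V_j$. This is a Laplacian system on $Z_j$ with the level-$j$ clusters contracted and loops deleted. Its right side consists of the cluster sums of $b-L_{Z_j}u_j$. If the contracted graph has more than $md_j^{-a}$ edges, abort and return zero.

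3. Using Lemma 2 with $\eta_j=d_j^{-(j+3)}$, compute an approximation $g_j\in V_j$ to $g_j^*$. This takes $O(\log^2d_j)$ trials.

4. If $j<J$, set $u_{j+1}=u_j+g_j-P_{j+1}g_j$. If $j=J$, return $u_J+g_J$.

**Cost.** Only edges between clusters matter in stage $j$. Fewer than $m/d_j$ of them belong to $T$, and these were listed when the hierarchy was built. The expected total is $O(m/q_j)=O(md_j^{-2a})$. By Markov's inequality, the probability of ever aborting is $O(d^{-a})$.

We store each $g_i$ only on $R_i$. A required entry of $u_j$ is computed in $O(j+1)$ time from
$$u_j(z)=\sum_{i<j}\big(g_i(\rho_i(z))-g_i(\rho_{i+1}(z))\big).$$
The cluster sums of $b$ are computed from fine to coarse, and the final output from coarse to fine. Each takes $O(\sum_j|R_j|)=O(n)$ work. The remaining work in stage $j$, apart from the trials, is $O(md_j^{-a}\log^2d_j)$ in expectation. These terms sum to $O(m)$. The depth is dominated by Proposition 8.

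**Accuracy.** Condition on the hierarchy and on sets $X_j$ satisfying (7). For the analysis, imagine that an oversized system is solved exactly instead of causing an abort.

Let $x^*=L_G^+b$. The case $b=0$ is trivial, so normalize $\|x^*\|_G=1$. For a random vector $v$, write $[v]=(\mathbb E\|v\|_G^2)^{1/2}$.

Let $x_j$ be the point of $u_j+V_j$ closest to $x^*$ in $\|\cdot\|_G$. Equivalently, it minimizes $\frac12\|v\|_G^2-b^\top v$ on that affine space. Put $y_j=u_j+g_j^*$ and $v_j=g_j-g_j^*$. We prove by induction that
$$[x_j-x^*]\le\sum_{i<j}\big(2\sqrt{3\alpha_i}+4/d_i\big),\qquad[u_j]+3\le d_j^{\,j+1}.\tag{10}$$
The sum is $O(d^{-1/16})$, and hence at most one. Both claims hold for $j=0$, because $V_0$ is the whole space.

Assume (10) for $j$. Then $[x_j]\le2$. The sample in stage $j$ is independent of $u_j$, so Lemma 9 gives
$$[y_j-x_j]\le2\sqrt{3\alpha_j}\le1.\tag{11}$$
Thus $[g_j^*]\le[y_j]+[u_j]\le d_j^{\,j+1}$. Since $L_{Z_j}\preceq d_jL_G$, step 3 gives
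$$\big(\mathbb E\|v_j\|_{Z_j}^2\big)^{1/2}\le\eta_j\sqrt{d_j}\,[g_j^*]\le d_j^{-3/2}.\tag{12}$$
This does not by itself make $[v_j]$ small. However, $Z_j$ contains $T$, so (4) controls the part of $v_j$ that we keep:
$$[v_j-P_{j+1}v_j]\le4/d_j.\tag{13}$$

The next affine space $u_{j+1}+V_{j+1}$ contains the point
$$u_{j+1}+P_{j+1}g_j^*=y_j+(v_j-P_{j+1}v_j).$$
The point $x_{j+1}$ is at least as close to $x^*$ as this one. So (11) and (13) prove the first claim of (10) for $j+1$. For the second claim, (4) and (13) give
$$[u_{j+1}]+3\le d_j^{\,j+1}\big(1+\sqrt{10d_j}\big)+4/d_j\le d_{j+1}^{\,j+2}.$$

The error of the output is $(x_J-x^*)+(y_J-x_J)+v_J$. By (10) and (11), the first two terms have root-mean-square norm $O(d^{-1/16})$.

For $v_J$, apply (T4) to the quadratic form of $Z_J$ on $V_J$, normalized by that of $G$. By (7), each random summand has norm at most $\alpha_J\le\log^{-2}M$. The deterministic part can be split into equally small summands. Hence, with probability $1-o(1)$, every $v\in V_J$ satisfies $\|v\|_G^2\le2\|v\|_{Z_J}^2$.

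Together with (12) and Markov's inequality, this shows that the error exceeds $1/2$ with probability $O(d^{-1/8})+o(1)$. Add the probabilities of an abort and of a failure of (7). The total is below $1/2$ when $d_*$ and $M$ are large. ∎

## 6. Vertex reduction

We use the diagonally dominant subsets and squaring of [PS, LPS, KLPSS]. Only a qualitative statement is needed. It is essential that $f$ below does not depend on $\bar d$.

**Proposition 11.** There is an absolute constant $C_V$, and for every $k\ge2$ a constant $f=f(k)\ge1$, with the following property. For any constant $\bar d$, a trial on an $(n,m)$-instance with $n\ge k$ and $m\le\bar dn$ can be performed using $C_V$ trials on $(n/k,fm)$-instances. The additional expected work is $O_{k,\bar d}(m)$ and the additional expected depth is $O_{k,\bar d}(\log M)$.

*Proof.* Call a connected graph $H$ an *$\eta$-reduction* of $G$ if there are a matrix $N\succeq0$ and a linear map $R$, taking zero-sum vectors to zero-sum vectors, such that for all $b\perp\mathbf1$,
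$$e^{-\eta}\,b^\top L_G^+b\le b^\top Nb+(Rb)^\top L_H^+(Rb)\le e^{\eta}\,b^\top L_G^+b.\tag{14}$$
Reductions compose, and their errors add. A spectral approximation is a reduction with $N=0$ and $R=I$.

Gaussian elimination of an independent set is a $0$-reduction. A vertex $v$ of weighted degree $W_v$ is replaced by a clique with weights $w_{vu}w_{vu'}/W_v$. Here $N_{vv}=1/W_v$, and $R$ distributes $b_v$ among the neighbors in proportion to the weights.

We describe a round that removes at least a $1/80$ fraction of the vertices.

*Choosing a set.* At least half of the vertices have unweighted degree at most twice the average. Select each of these with probability $1/10$. Let $F$ consist of the selected vertices that send at most $1/5$ of their weighted degree to selected vertices, and let $C$ be its complement.

By Markov's inequality, $F$ contains at least a $1/40$ fraction of all vertices in expectation. Repeat until it contains a $1/80$ fraction. For $u\in F$, let $\mathrm{in}(u)$ and $\mathrm{out}(u)$ be its weights to $F$ and to $C$. Put $\varphi=\max_{u\in F}\mathrm{in}(u)/\mathrm{out}(u)$, so initially $\varphi\le1/4$.

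*Squaring.* Add a copy $u'$ of each $u\in F$. Replace each edge $uc$ from $F$ to $C$ by $uc$ and $u'c$. Replace each edge $uv$ inside $F$ by $uv'$ and $u'v$. All replacement edges get half the old weight. This is a $0$-reduction in which $R$ splits $b_u$ equally between $u$ and $u'$, since copying the old solution solves the new system.

The copies form an independent set, and we eliminate them. In each resulting clique, use (T3) with error $\eta\le1/2$ separately on the edges inside $F$ and on the other edges.

Spectral approximation preserves weighted degrees within $e^{\pm\eta}$. So the new value of $\mathrm{in}(u)$ is at most $e^\eta\varphi\,\mathrm{in}(u)/2$, while the new $\mathrm{out}(u)$ is at least half the old one. Thus $\varphi$ becomes at most $2\varphi^2$. After $t$ squarings, $\varphi\le2^{-2^t}$.

*Eliminating $F$.* Orient the remaining edges inside $F$. Replace each edge $u\to v$ by edges $uc$ of weight $w_{uv}w_{vc}/\mathrm{out}(v)$, for $c\in C$. By the triangle inequality, the energy norm of any vector $x$ changes by at most
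$$\Big(\sum_{u\to v}\sum_{c\in C}\frac{w_{uv}w_{vc}}{\mathrm{out}(v)}(x_v-x_c)^2\Big)^{1/2},$$
which is at most $\sqrt\varphi$ times its previous value. For each $v$, sparsify the edges created through $v$ using (T3). Now $F$ is independent. Eliminate it and sparsify each clique. This ends the round.

*Parameters and cost.* We stop when at most $n/k$ vertices remain, which takes at most $s=\lceil80\ln k\rceil$ rounds. Choose $t$ large and then $\eta$ small, depending only on $k$, so that each round has error at most $1/(10s)$.

Every use of (T3) is on the neighbors of one vertex $v$, and leaves $O(\deg(v)/\eta^2)$ edges. Each of the at most $s(t+2)$ steps therefore multiplies the edge bound by $O(\eta^{-2})$. This defines $f(k)$.

Within each round, degrees in $F$ stay bounded in terms of $k$ and $\bar d$. So every local computation takes constant time. The construction, and the application of $N$, $R$ and $R^\top$, take the stated work and depth.

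*The trial.* We now have a $1/10$-reduction $H$. Let $z=L_H^+Rb$. Compute $\tilde z$ by Lemma 2 with accuracy $1/10$, which takes an absolute constant number of trials. Return $Nb+R^\top\tilde z$.

Normalize $\|L_G^+b\|_G=1$. Inequality (14) and duality give
$$\|Nb+R^\top z-L_G^+b\|_G\le e^{0.1}-1,\qquad\|z\|_H\le e^{0.05},\qquad\|R^\top y\|_G\le e^{0.05}\|y\|_H\ \text{ for all }y.$$
With probability at least $3/4$, $\|\tilde z-z\|_H\le\|z\|_H/5$. The error is then at most $e^{0.1}-1+e^{0.1}/5<1/2$. ∎

**Weight range.** Whenever we use (T3), we run it with error $\eta/2$ and then add to each retained edge $\eta/4$ times its old weight. The error stays at most $\eta$, and no retained weight shrinks by more than a constant factor. No new weight exceeds $e^\eta$ times the old weighted degree of an endpoint.

Consequently, if all weights lie in $[2^{-K},2^K]$ with $K\ge\log M$, then Propositions 10 and 11 produce weights in $[2^{-O(K)},2^{O(K)}]$.

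## 7. Proof of Theorem 1

By Lemma 2, it suffices to perform one trial on the input graph in $O(M)$ expected work and $O(\Lambda^{16}\log^2M)$ expected depth.

Choose constants in the following order.

1. Choose $k\ge3$ with $C_V(3/k)^\theta\le1/2$, and put $f=f(k)$.
2. Choose $\beta\in(0,1)$ with $(kf)^\beta\le2$.
3. Let $C_E\log^2d_j$ bound the number of trials in stage $j$ of Proposition 10. Choose $\bar d\ge d_*$ so that, for every $d\ge\bar d$,
$$\sum_{j\ge0}C_E\log^2d_j\cdot d_j^{-a\beta\theta}\le\tfrac12 .$$
This is possible because $d_j=d\gamma^{-j}$ grows geometrically.

Define the potential
$$\Psi(n,m)=n^{1-\beta}m^\beta+\frac m{kf\bar d}.$$
Since $n\le m$, we have $m/(kf\bar d)\le\Psi\le2m$.

**The recursion.** Regard the input as an $(M,M)$-instance. Perform a trial on an $(n,m)$-instance as follows.

- If $\Psi(n,m)\le\Psi_*:=M/\log^{10}M$, merge parallel edges and use (T5), cut off at its stated resource bounds. Graphs of constant size are solved directly.
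- Otherwise, if $m/n<\bar d$, use Proposition 11.
- Otherwise, use Proposition 10.

At every internal node of the recursion tree,
$$\sum_{\text{children}}\big(\Psi_{\rm child}/\Psi\big)^\theta\le\tfrac12.\tag{15}$$
For edge reduction, a stage-$j$ child has $\Psi_{\rm child}\le d_j^{-a\beta}\Psi$, so (15) follows from the choice of $\bar d$. For vertex reduction, $m/\bar d\le n\le\Psi$, and hence
$$\Psi(n/k,fm)=\frac{(kf)^\beta}k\,n^{1-\beta}m^\beta+\frac m{k\bar d}\le\frac3k\,\Psi .$$
So (15) follows from the choice of $k$.

**The hypotheses hold throughout.** By (15), $\Psi$ at least halves at each step. Every internal node therefore has $\Psi_*/2\le m=O(M)$.

Vertex reduction produces a ratio $m/n$ of at most $kf\bar d$. Edge reduction produces ratios $d_j^{1-a}\in[1,2\log^{16}M]$. Thus (2) holds whenever Proposition 10 is used, and $n\ge k$ whenever Proposition 11 is used.

The recursion has $O(\log\log M)$ levels. The exponents of the weights therefore grow by only a polylogarithmic factor, and still fit in $O(1)$ words. By induction from the leaves, every call is a valid trial.

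**Work.** Since $\theta\le1$, inequality (15) also holds with exponent one. Summing over all nodes gives
$$\sum\Psi=O(M),\qquad\sum\Psi^\theta=O(M^\theta).$$
Each internal node does $O(m)=O(\Psi)$ expected work of its own, for a total of $O(M)$. For the leaves,
$$\sum_{\text{leaves}}\Psi\le\Psi_*^{1-\theta}\sum\Psi^\theta=O(M/\log^5M).$$
By (T5), their total work is $O(M)$ as well.

**Depth.** The number of internal nodes is $O((M/\Psi_*)^\theta)=O(\Lambda^{10})$. Each has expected depth $O(\Lambda^6\log^2M)$ of its own, and has $O((\log\log M)^3)$ children. Each leaf has expected depth $O(\log^2M\log\log M)$.

Even when all calls are executed one after another, the expected depth is
$$O(\Lambda^{16}\log^2M)=O(\log^{2+16\theta}M).$$

Finally, apply Lemma 2 with $\eta=\varepsilon$ and rescale $\theta$. For the original matrix, $M=O(m)$ and $\log M=O(\log n)$. This proves Theorem 1. ∎
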